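\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Comm}{\operatorname{Comm}}

\begin{document}

\title[Lattices acting on totally disconnected groups]{Actions of higher rank lattices on totally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This article concerns a fixed point property introduced by Shalom and Willis \cite{SW}, the \emph{outer commensurator-normalizer property}. They established it for arithmetic Chevalley groups by means of bounded generation, a method which reaches no cocompact lattice. We prove it for \emph{every} lattice in a simple Lie group of higher rank, and for most irreducible lattices in products. Throughout, $G$ is a connected linear semi-simple Lie group without compact factors.

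\begin{theorem}\label{main}
Let $\G$ be an irreducible lattice in $G$, where $G$ has real rank at least two. Assume that some simple factor of $G$ has property (T), or that $\G$ is non-uniform. Then every action of $\G$ by automorphisms on a totally disconnected locally compact group $H$ preserves a compact open subgroup of $H$.
\end{theorem}

In terms of abstract groups, this is the outer property itself.

\begin{theorem}\label{outer}
Let $\G$ be as in Theorem \ref{main} and let $\varphi:\G\to\Delta$ be a homomorphism to any group. If a subgroup $\Lambda\subset\Delta$ is commensurated by $\varphi(\G)$, then $\varphi(\G)$ normalises a subgroup commensurable with $\Lambda$.
\end{theorem}

\begin{remark}
The argument of \cite{SW} applies to lattices which are boundedly generated by unipotent elements. Cocompact lattices are never boundedly generated \cite{CRRZ}, and as far as we know Theorem \ref{main} was open for each of them. Examples now covered are the norm one group of an order in a central cubic division algebra over $\Q$, and $SO(q)(\Z[\sqrt2])$ for $q=x_1^2+\dots+x_n^2-\sqrt2(y_1^2+y_2^2)$, $n\geq3$.

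The case $\Delta=\G$ of Theorem \ref{outer} is the setting of the Margulis--Zimmer conjecture, which Shalom, Venkataramana and Willis \cite{SVW} proved for non-uniform lattices. Their proof uses that $\Lambda$ is a Zariski dense subgroup of $\G$. In Theorem \ref{outer}, $\Lambda$ need not meet $\varphi(\G)$ at all.

Our starting point is their idea that bounded generation can be avoided. One shows that Willis' scale, an integer, is trivial on a single subgroup attached to a parabolic, and leaves the rest to a rigidity theorem. They use an integral unipotent radical, whose elements are distorted, and they remark that divisibility can serve in place of distortion. We use a one-parameter subgroup of $G$ on a wall of a Weyl chamber. Its scale on $H$ is the mean of a cocycle, and a spectral gap for its centraliser makes this mean integral. Divisibility then makes it zero.
\end{remark}

This argument takes place on $G/\G$, and works over other $G$-spaces as well. Let $\cB(H)$ be the set of compact open subgroups of $H$, with the metric
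\[d(V,W)=\log[V:V\cap W]+\log[W:V\cap W].\]
Suppose $H$ is second countable and $G$ acts on a standard probability space $(X,m)$, preserving $m$. We call a Borel cocycle $\alpha:G\times X\to\Aut(H)$ \emph{square integrable} if $x\mapsto d(V,\alpha(g,x)V)$ lies in $L^2(X)$ for every $g\in G$. This does not depend on $V\in\cB(H)$.

\begin{theorem}\label{cocycle}
Assume that $G$ has a simple factor of real rank at least two, or two simple factors with property (T), and that each simple factor is ergodic on $X$. For every square integrable cocycle $\alpha:G\times X\to\Aut(H)$ there is a measurable map $x\mapsto V_x\in\cB(H)$ such that, for each $g\in G$,
\[\alpha(g,x)V_x=V_{gx}\quad\text{for almost every }x.\]
\end{theorem}

\begin{corollary}\label{inner}
For $G$ and $X$ as in Theorem \ref{cocycle}, let $\alpha$ be a cocycle with values in a second countable totally disconnected locally compact group $H$, square integrable for the conjugation action. Then $\alpha$ is cohomologous to a cocycle with values in the normaliser of a compact open subgroup.
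\end{corollary}

For square integrable cocycles, this extends Zimmer's superrigidity theorem with $p$-adic algebraic targets \cite{Zi} to arbitrary totally disconnected targets.

Theorem \ref{main} leaves out one family: the cocompact lattices in products of groups locally isomorphic to $SO(n,1)$ or $SU(n,1)$. We do not prove it for them. For these lattices it would imply property FW, which was conjectured by Cornulier \cite{Cor} (see also \cite{Zh}).

Theorem \ref{outer} also restricts homomorphisms to abstract commensurators, as we show in Section \ref{homs}.

\begin{theorem}\label{comm}
Let $\G$ be as in Theorem \ref{main}. Let $\Lambda$ be a non-abelian free group of finite rank, or the fundamental group of a closed orientable hyperbolic surface. Then every homomorphism $\G\to\Comm(\Lambda)$ has finite image.
\end{theorem}

\section{Generalities on Totally Disconnected and Semi-simple Groups}

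\subsection{Commensurated Subgroups and Completions}\label{completion}

It suffices to prove Theorem \ref{main} for second countable $H$. Indeed, assume that case. In Theorem \ref{outer} we may suppose that $\Lambda$ and $\varphi(\G)$ generate $\Delta$. The $\Lambda$-orbits on $\Delta/\Lambda$ are then finite, and $\Delta/\Lambda$ is countable. The closure $H$ of $\Delta$ in $\operatorname{Sym}(\Delta/\Lambda)$ is a second countable totally disconnected locally compact group, and $\Lambda$ is the preimage of a compact open subgroup \cite[Section 3]{SW}. Let $\G$ act on $H$ by conjugation. The preimage $\Lambda'$ of an invariant compact open subgroup is commensurable with $\Lambda$ and normalised by $\varphi(\G)$. This gives Theorem \ref{outer}.

Note that $\Lambda'$ contains an intersection of finitely many conjugates of $\Lambda$. For an arbitrary $H$ in Theorem \ref{main}, take $\Delta=H\rtimes\G$ and $\Lambda\in\cB(H)$. Then $\Lambda'\cap H$ is compact, open and $\G$-invariant.

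From now on $H$ is second countable, and $\mu$ is a left Haar measure on $H$.

\subsection{Closed Subgroups}

By a \emph{coset} we mean a left coset of a compact open subgroup. There are countably many, say $C_1,C_2,\dots$. The space $\Sub(H)$ of closed subgroups is compact and metrisable in the Chabauty topology. This topology is generated by the clopen sets $\{R: R\text{ meets }C_k\}$ and their complements. The function
\[\Phi(R)=\sum_{k:\ R\text{ meets }C_k}2^{-k}\]
is continuous, and strictly increasing with respect to inclusion.

For $R\in\Sub(H)$ with Haar measure $\mu_R$, and $V,W\in\cB(H)$, put
\begin{equation}\label{bdef}
b_R(V,W)=\log\frac{\mu_R(R\cap W)}{\mu_R(R\cap V)}=\log\frac{[R\cap W:R\cap V\cap W]}{[R\cap V:R\cap V\cap W]}.
\end{equation}
The product of the two indices is at most $e^{d(V,W)}$. They depend only on which of the finitely many cosets of $V\cap W$ in $V\cup W$ meet $R$. So $b_R(V,W)$ is continuous in $R$. For $\tau\in\Aut(H)$ we have
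\[b_R(V,W)+b_R(W,W')=b_R(V,W'),\qquad b_{\tau R}(\tau V,\tau W)=b_R(V,W).\]

\subsection{Vectors in $L^2(H)$}

An automorphism $\tau$ acts on $L^2(H)$ by the unitary operator $\sigma_\tau$ which is a positive multiple of $\phi\mapsto\phi\circ\tau^{-1}$. The unit vectors $e_V=\mu(V)^{-1/2}1_V$ satisfy
\begin{equation}\label{overlap}
\sigma_\tau e_V=e_{\tau V},\qquad\langle e_V,e_W\rangle=e^{-d(V,W)/2}.
\end{equation}
The next lemma is a measurable form of a theorem of Schlichting \cite{Sch} and Bergman--Lenstra \cite{BL}.

\begin{lemma}\label{vector}
There is a Borel $\Aut(H)$-equivariant map $\phi\mapsto V(\phi)$ from the unit sphere of $L^2(H)$ to $\cB(H)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the left regular representation. For $V\in\cB(H)$ put
\[\delta(V)=\sup_{v\in V}\|\lambda(v)\phi-\phi\|,\qquad J(V)=\mu(V)(1-\delta(V)).\]
Coefficients of $\lambda$ vanish at infinity, so $K=\{h:\|\lambda(h)\phi-\phi\|\leq1\}$ is compact. If $J(V)>0$ then $V\subset K$. Since $\delta(V)$ is small for small $V$, the supremum $J^*$ of $J$ is positive and finite. We claim that $\mathcal M=\{V:J(V)>\frac34J^*\}$ is finite.

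Choose $V_0$ with $\delta(V_0)<3J^*/(16\mu(K))$. Let $V\in\mathcal M$; then $\delta(V_0)<\frac14(1-\delta(V))$. The open subgroup $W=\bigcap_{v\in V}vV_0v^{-1}$ is normalised by $V$, and $\delta(VW)\leq\delta(V)+\delta(V_0)$. If $W\not\subset V$, then $\mu(VW)\geq2\mu(V)$, and so $J(VW)\geq\frac32J(V)>J^*$, which is impossible. Hence $V$ lies between the open subgroup $\bigcap_{k\in K}kV_0k^{-1}$ and the compact set $K$. This proves the claim.

Let $V(\phi)$ be the intersection of the members of $\mathcal M$. An automorphism rescales $J$ by a constant, so the map is equivariant. It is Borel because $\cB(H)$ is countable and each $J(V)$ is continuous in $\phi$.
\end{proof}

\subsection{Simple Lie Groups with Property (T)}

We use the following theorem of Cowling \cite{Cow}, in the form given by \cite{CHH}. If $G_1$ is a simple Lie group with finite centre and property (T), there is an integer $k$ such that $\pi^{\otimes k}$ is tempered for every unitary representation $\pi$ of $G_1$ without invariant vectors. It has two consequences for such a $\pi$.

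\smallskip
(T1) A discrete non-abelian free subgroup $F\subset G_1$ has no almost invariant vectors in $\pi$. This is because $\pi^{\otimes k}|_F$ is weakly contained in $\ell^2(F)$.

\smallskip
(T2) Let $(a^t)$ be a non-trivial $\R$-split one-parameter subgroup, and $v$ a vector fixed by a maximal compact subgroup of $G_1$. Then $\langle\pi(a^t)v,v\rangle$ decays exponentially. This is because its $k$-th power is dominated by a multiple of the Harish-Chandra function.

\section{A Result on Contraction Groups of Cocycles}

In this section a group $Z$ acts on $(X,m)$ preserving $m$, and $\alpha:Z\times X\to\Aut(H)$ is a cocycle, measurable in $x$. Fix $V\in\cB(H)$ and a \emph{central} element $T\in Z$ such that $d(V,\alpha(T,x)V)$ is integrable. For $O\in\cB(H)$ write
\[O_n=O_n(x)=\alpha(T^n,x)^{-1}O.\]
Thus $V_0=V$. By subadditivity, the limit
\[\chi(T)=\lim_{n\to\infty}\frac1n\int\log[V_n:V_n\cap V_0]\,dm\]
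exists. When $X$ is a point, it is the logarithm of the scale of $\alpha(T)^{-1}$.

\begin{proposition}\label{contraction}
There is a measurable map $S:X\to\Sub(H)$ such that $\alpha(g,x)S(x)=S(gx)$ almost everywhere for each $g\in Z$, and
\[\int b_{S(x)}(V_0,V_1(x))\,dm(x)=\chi(T).\]
\end{proposition}

For a single automorphism, Baumgartner and Willis \cite{BW} showed that the scale is the modulus of the automorphism on the closure of a contraction group. Proposition \ref{contraction} is a version of this for cocycles. The telescoping sum in its proof is modelled on the use of horofunctions by Karlsson and Ledrappier \cite{KL}.

\subsection{Random Subgroups}

Let $\cP$ be the set of probability measures on $X\times\Sub(H)$ which project to $m$. We think of $\nu\in\cP$ as the law of a random pair $(x,R)$. With the weak$^*$ topology of the dual of $L^1(X;C(\Sub(H)))$, the set $\cP$ is compact and metrisable. The map $\widehat T(x,R)=(Tx,\alpha(T,x)R)$ acts continuously on $\cP$. The functionals $\int\Phi(R)\,d\nu$ and
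\[b(\nu)=\int b_R(V_0,V_1(x))\,d\nu\]
are continuous.

Call $\nu$ \emph{contracting} if for every $O\in\cB(H)$ and every coset $C$,
\begin{equation}\label{contr}
\frac1n\sum_{j=1}^n\nu\{(x,R):R\text{ meets }C\text{ but }R\cap O_j(x)\text{ does not}\}\longrightarrow0.
\end{equation}
It is equivalent to ask that $\frac1n\sum_{j\leq n}\int(\Phi(R)-\Phi(R\cap O_j))\,d\nu\to0$ for every $O$. As there are countably many cosets, \eqref{contr} persists when $C$ depends measurably on $x$. We identify a measurable map $X\to\Sub(H)$ with the measure on its graph.

\begin{lemma}\label{largest}
There is a contracting map $S:X\to\Sub(H)$ such that, for every contracting $\nu\in\cP$, we have $R\subset S(x)$ for $\nu$-almost all $(x,R)$. It is $Z$-equivariant.
\end{lemma}

\begin{proof}
Let $R^1,R^2,\dots$ be random subgroups with contracting laws, taken independent given $x$. Let $R$ be the closed subgroup they generate. We first check that $R$ is contracting.

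The group $R$ meets $C$ if and only if there are cosets $D_1,\dots,D_l$ and indices $i_1,\dots,i_l$ such that $D_1\cdots D_l\subset C$ and each $R^{i_s}$ meets $D_s$. There are countably many such data, so finitely many suffice outside an event of probability $\epsilon$. If each $R^{i_s}\cap O_j$ meets $D_s$, then $R\cap O_j$ meets $C$. So the upper limit in \eqref{contr} is at most $\epsilon$.

The trivial subgroup is contracting. Choose the $R^i$ so that their expected values of $\Phi$ tend to the supremum over all contracting laws. Then $R$ attains this supremum. If $R'$ is contracting and independent of $R$ given $x$, the closed subgroup generated by $R$ and $R'$ is contracting too. Since $\Phi$ is strictly increasing, $R'\subset R$ almost surely. Taking for $R'$ an independent copy of $R$, we see that $R$ is a function $S(x)$ of $x$.

Let $g\in Z$ and put $S'(x)=\alpha(g,x)^{-1}S(gx)$. Given $O$ and $\epsilon$, choose $O'$ with $O'\subset\alpha(g,y)O$ for all $y$ outside a set of measure $\epsilon$. Since $g$ commutes with $T$,
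\[\alpha(g,x)O_j(x)=\alpha(T^j,gx)^{-1}\alpha(g,T^jx)O.\]
For each $j$, it follows that $\alpha(g,x)(S'(x)\cap O_j(x))$ contains $S(gx)\cap O'_j(gx)$ outside a set of measure $\epsilon$. Applying \eqref{contr} for $S$ with the cosets $\alpha(g,x)C$ shows that $S'$ is contracting. So $S'\subset S$. The same inclusion for $g^{-1}$ gives equality.
\end{proof}

\subsection{A Contracting Subgroup of Full Exponent}

Let $\nu\in\cP$ be $\widehat T$-invariant, and let $O\subset V$ be an open subgroup. Write $\nu_j^O$ for the law of $(x,R\cap O_j(x))$. Then $\widehat T\nu_j^O=\nu_{j-1}^O$. So every limit point of the averages $\frac1n\sum_{j=1}^n\nu_j^O$ is $\widehat T$-invariant. Moreover, $b(\nu_{n-i}^O)=\int b_{R\cap O_n}(V_i,V_{i+1})\,d\nu$. Summing over $0\leq i<n$ gives
\begin{equation}\label{telescope}
\sum_{j=1}^nb(\nu_j^O)=\int\log[R\cap O_n:R\cap O_n\cap V_0]\,d\nu .
\end{equation}
The integrand is at least $b_R(V_0,V_n)-\log[V:O]$, and $\int b_R(V_0,V_n)\,d\nu=n\,b(\nu)$. Hence
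\begin{equation}\label{lower}
\sum_{j=1}^nb(\nu_j^O)\geq n\,b(\nu)-\log[V:O].
\end{equation}

\begin{lemma}\label{exists}
There is a contracting, $\widehat T$-invariant $\nu\in\cP$ with $b(\nu)\geq\chi(T)$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the compact set of invariant $\nu$ with $b(\nu)\geq\chi(T)$. Apply \eqref{telescope} to the constant subgroup $R=H$ and to $O=V$. A limit point of the resulting averages lies in $\mathcal I$, so $\mathcal I$ is not empty.

Choose $\nu\in\mathcal I$ minimising $\int\Phi\,d\nu$, and let $O\subset V$. By \eqref{lower}, every limit point of $\frac1n\sum_j\nu_j^O$ lies in $\mathcal I$. By minimality,
\[\liminf_n\frac1n\sum_{j=1}^n\int\Phi(R\cap O_j)\,d\nu\geq\int\Phi(R)\,d\nu.\]
Since $\Phi(R\cap O_j)\leq\Phi(R)$, this gives \eqref{contr} for $O\subset V$. The condition for $O\cap V$ implies the one for $O$, so $\nu$ is contracting.
\end{proof}

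\subsection{Proof of Proposition \ref{contraction}}

Take $S$ from Lemma \ref{largest} and $\nu$ from Lemma \ref{exists}. The graph measure of $S$ is $\widehat T$-invariant. The number $b_R(V_0,V_1(x))$ is bounded by an integrable function of $x$, and for each $x$ it is determined by whether $R$ meets finitely many cosets. Since $S$ is contracting, \eqref{telescope} with $O=V$ gives
\[\int b_{S(x)}(V_0,V_1)\,dm=\lim_n\frac1n\int\log[S\cap V_n:S\cap V_n\cap V_0]\,dm.\]
The index on the right counts the cosets of $V_0$ which meet $S\cap V_n$, so it is monotone in $S$. As $S\subset H$, the limit is at most $\chi(T)$. As $R\subset S(x)$ for $\nu$-almost all $(x,R)$, it is at least $b(\nu)\geq\chi(T)$, by \eqref{telescope} and \eqref{lower}. \qed

\section{Proof of Theorem \ref{cocycle} and of Corollary \ref{inner}}

We choose a simple factor $G_1$ with property (T) and a non-trivial $\R$-split one-parameter subgroup $(a^t)\subset G_1$. We also choose a discrete non-abelian free group $F$ which centralises $(a^t)$ and lies in a simple factor with property (T).

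This is possible under either hypothesis. If $G_1$ has real rank at least two, take $(a^t)$ in the kernel of a restricted root, and take $F$ in the corresponding subgroup locally isomorphic to $SL_2(\R)$. Otherwise take $F$ in a second factor with property (T).

Write $a=a^1$, fix $V\in\cB(H)$, and put
\[\ell(g)=\int d(V,\alpha(g,x)V)\,dm(x).\]
This function is finite, measurable, symmetric and subadditive. It is therefore bounded on compact sets.

\subsection{Vanishing of the Exponent}

\begin{proposition}\label{zero}
We have $\ell(a^n)=o(n)$.
\end{proposition}

\begin{proof}
Since $\ell(a^n)/n\to\chi(a)+\chi(a^{-1})$, it is enough by symmetry to prove that $\chi(a)=0$. Apply Proposition \ref{contraction} with $T=a$ and $Z$ the centraliser of $a$ in $G$. By the equivariance of $S$,
\[\beta(g,x)=b_{S(x)}(V,\alpha(g,x)^{-1}V)\qquad(g\in Z)\]
is a real valued cocycle, and $\int\beta(a,x)\,dm=\chi(a)$.

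By \eqref{bdef}, $e^{\beta}$ is a positive rational number. Let $\beta_p(g)$ be its $p$-adic valuation, viewed as a function of $x$. Then $\beta=\sum_p\beta_p\log p$, and
\[\sum_p|\beta_p(g)(x)|\log p\leq d(V,\alpha(g,x)V).\]
So each $\beta_p$ is an \emph{integer valued} cocycle with $\beta_p(g)\in L^2(X)$. It suffices to show that $c(t)=\int\beta_p(a^t)\,dm$ vanishes. Note that $c:\R\to\R$ is additive.

Let $\Omega$ be a finite symmetric generating set of $F$, and let $P\phi=|\Omega|^{-1}\sum_{s\in\Omega}\phi\circ s$. The factor containing $F$ is ergodic on $X$. By (T1), $P-1$ is invertible on the space $L^2_0(X)$ of functions of mean zero. For $s\in\Omega$, the relation $sa^t=a^ts$ gives
\[\beta_p(s)\circ a^t-\beta_p(s)=\beta_p(a^t)\circ s-\beta_p(a^t).\]
Let $\psi$ be the projection of $|\Omega|^{-1}\sum_s\beta_p(s)$ to $L^2_0(X)$, and put $f=(P-1)^{-1}\psi$. Averaging the identity over $s$ and applying $(P-1)^{-1}$, we obtain
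\[f\circ a^t-f=\beta_p(a^t)-c(t).\]
(This use of a commuting subgroup is familiar from the cohomology of products; compare \cite{Sh}.)

As $\beta_p(a^t)$ is an integer, the function $u=e^{2\pi if}$ satisfies $u\circ a^t=e^{-2\pi ic(t)}u$. For $t\neq0$, the transformation $a^t$ is mixing by the Howe--Moore theorem \cite[Chapter 2]{Zi}, so its only eigenvalue is $1$. Thus $c(t)\in\Z$ for all $t$. A homomorphism from the divisible group $\R$ to $\Z$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{cocycle}}

We now play subexponential growth against property (T), as is done in the Zimmer programme (see \cite{BFH}). Define a unitary representation of $G$ on $L^2(X;L^2(H))$ by
\[(\pi(g)\phi)_{gx}=\sigma_{\alpha(g,x)}\phi_x.\]
It is measurable, hence continuous. Let $w$ be the constant function $e_V$. By \eqref{overlap} and Jensen's inequality, $\langle\pi(g)w,w\rangle\geq e^{-\ell(g)/2}$. Let $v$ be the average of $w$ over a maximal compact subgroup of $G_1$. Since $\ell$ is subadditive and bounded on that subgroup, Proposition \ref{zero} gives
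\[\langle\pi(a^n)v,v\rangle\geq e^{-\ell(a^n)/2-O(1)}=e^{-o(n)}.\]
By (T2), $\pi$ has a $G_1$-invariant unit vector $\phi$. As $G_1$ is ergodic, $\|\phi_x\|=1$ almost everywhere. Using Lemma \ref{vector}, put $V_x=V(\phi_x)$. This map is $G_1$-equivariant.

Let $G'$ be the product of the other simple factors. For $g\in G'$, the function $x\mapsto d(V_{gx},\alpha(g,x)V_x)$ is $G_1$-invariant. It is therefore equal to a constant $\rho(g)$, which is either $0$ or at least $\log2$. The vector $w':x\mapsto e_{V_x}$ satisfies $\langle\pi(g)w',w'\rangle=e^{-\rho(g)/2}$, so $\rho$ is continuous. Since $G'$ is connected, $\rho=0$. Hence $x\mapsto V_x$ is $G$-equivariant. \qed

\subsection{Proof of Corollary \ref{inner}}

By ergodicity, almost all the subgroups $V_x$ lie in one conjugacy class. Write $V_x=h(x)Vh(x)^{-1}$ with $h$ measurable. Then $h(gx)^{-1}\alpha(g,x)h(x)$ normalises $V$. \qed

\section{A Result on Lattices of Rank One over a Number Field}

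For non-uniform lattices without property (T) we argue with integral unipotent radicals, starting from the same two results as \cite{SVW}.

\begin{proposition}\label{rankone}
Let $K$ be a number field with infinitely many units, and let $\mathbf G$ be an adjoint absolutely simple $K$-group of $K$-rank one. Let $\G\subset\mathbf G(K)$ be commensurable with $\mathbf G(O_K)$. Then every action of $\G$ on $H$ by automorphisms preserves a compact open subgroup.
\end{proposition}

\subsection{Bounded Groups of Automorphisms}

Let a group $\Sigma$ act on $H$. Call $V\in\cB(H)$ \emph{$\Sigma$-finite} if its $\Sigma$-orbit is finite. Call $\Sigma$ \emph{bounded} if such a $V$ exists. In that case the intersection of the orbit is $\Sigma$-invariant.

For bounded $\Sigma$, let $N(\Sigma)$ be the intersection of all invariant compact open subgroups. Let $W(\Sigma)$ be the set of elements with relatively compact orbit. It is an open subgroup. If $V$ is invariant, then $h\in W(\Sigma)$ exactly when the coset $hV$ has a finite orbit. The group $N(\Sigma)$ is the \emph{nub} studied by Reid \cite{Re}, and the following lemma is close to results in \cite{Re} and \cite{SW}.

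\begin{lemma}\label{nub}
Let $\Sigma$ and $\Sigma'$ be bounded.

(1) $V\in\cB(H)$ is $\Sigma$-finite if and only if $N(\Sigma)\subset V\subset W(\Sigma)$.

(2) $N(\Sigma)$ is normal in $W(\Sigma)$.

(3) If $N(\Sigma)\subset W(\Sigma')$ and $N(\Sigma')\subset W(\Sigma)$, then some $V$ is both $\Sigma$-finite and $\Sigma'$-finite.

(4) If $\Sigma'$ normalises $\Sigma$, then $\Sigma\Sigma'$ is bounded.
\end{lemma}

\begin{proof}
(1) If $V$ is $\Sigma$-finite, consider the intersection and the union of its orbit. Conversely, if $N(\Sigma)\subset V$, then by compactness $V$ contains an invariant $V'\in\cB(H)$. If also $V\subset W(\Sigma)$, then $V$ is a finite union of cosets of $V'$, each with a finite orbit.

(2) If $h\in W(\Sigma)$ and $V$ is invariant, then $hVh^{-1}$ is $\Sigma$-finite, so it contains $N(\Sigma)$. Now intersect over $V$.

(3) Both nubs are compact normal subgroups of the open group $W(\Sigma)\cap W(\Sigma')$. Multiply their product by a compact open subgroup of that group, and apply (1).

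(4) The compact group $N(\Sigma)$ is $\Sigma'$-invariant, so it lies in $W(\Sigma')$. The open group $W(\Sigma)$ is $\Sigma'$-invariant, so it contains $N(\Sigma')$. Take $V$ as in (3). Its $\Sigma\Sigma'$-orbit is the union of the finite sets $\Sigma sV=s\Sigma V$, and $sV$ takes finitely many values for $s\in\Sigma'$.
\end{proof}

We recall Willis' theory \cite{W1,W2}, as summarised in \cite[Section 2]{SW}. The scale of an automorphism $t$ is $s(t)=\min_V[tV:tV\cap V]$. It satisfies $s(t^n)=s(t)^n$ for $n\geq1$, and $\langle t\rangle$ is bounded if and only if $s(t)=s(t^{-1})=1$. Put $V_\pm=\bigcap_{n\geq0}t^{\pm n}V$. The minimum is attained at $V$ exactly when $V=V_+V_-$ and $\bigcup_nt^nV_+$ is closed. Such a $V$ is called \emph{tidy}, and it is then tidy for $t^{-1}$ as well. For tidy $V$,
\begin{equation}\label{forward}
V_-=\{h\in V:\{t^n(h)\}_{n\geq0}\text{ is relatively compact}\}.
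\end{equation}
To see this, write such an $h$ as $h_+h_-$. By Baire's theorem the groups $t^nV_+$ are open in their union. So the forward orbit of $h_+$ lies in one of them, and this gives $h_+\in V_-$.

\subsection{The Cusps}

Let $\G$ be as in Proposition \ref{rankone}. We label the minimal $K$-parabolic subgroups $P_\xi$ by \emph{cusps} $\xi$. Let $U_\xi$ be the unipotent radical of $P_\xi$, and put $\Sigma_\xi=\G\cap U_\xi(K)$. The group $U_\xi(K)$ acts simply transitively on the cusps other than $\xi$. We use the following known facts.

\smallskip
(A) A unipotent $u\in\G$ has word length $|u^n|=O(\log n)$ \cite{LMR}.

(B) For $\xi\neq\eta$, finite index subgroups of $\Sigma_\xi$ and $\Sigma_\eta$ generate a finite index subgroup of $\G$ \cite{Ve}.

(C) Finite index subgroups of $\G$ have finite abelianisation \cite{Ma}.

\smallskip
Fix a unit $\varepsilon\in O_K^*$ of infinite order. For $\xi\neq\eta$, let $t_{\xi\eta}$ be the element of the maximal $K$-split torus of $P_\xi\cap P_\eta$ which acts on $U_\xi^{\rm ab}=U_\xi/[U_\xi,U_\xi]$ as the scalar $\varepsilon$. Some power of it lies in $\G$, and $t_{\eta\xi}=t_{\xi\eta}^{-1}$. If $\zeta=u\eta$ with $u\in U_\xi(K)$, then $t_{\xi\zeta}=ut_{\xi\eta}u^{-1}$. Below, a \emph{power} of $t_{\xi\eta}$ means a positive power lying in $\G$.

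\begin{lemma}\label{cusp}
For each cusp $\xi$ there is $V_\xi\in\cB(H)$ which is fixed by $\Sigma_\xi$ and, for each $\eta\neq\xi$, by a power of $t_{\xi\eta}$.
\end{lemma}

\begin{proof}
For $u\in\Sigma_\xi$, fact (A) gives $n\log s(u)\leq d(V,u^nV)=O(\log n)$. So $s(u)=1$, and $\langle u\rangle$ is bounded; this is the argument of \cite{SW}. The group $\Sigma_\xi$ has a subnormal series with cyclic quotients, so it is bounded by Lemma \ref{nub}(4).

Fix $\eta$ and a power $t$ of $t_{\xi\eta}$. Then $t$ preserves $N=N(\Sigma_\xi)$ and $W=W(\Sigma_\xi)$. Take $V^0\subset W$ tidy for $t|_W$, and put $V=V^0N$. Since $[tV:tV\cap V]\leq[tV^0:tV^0\cap V^0]$, the group $V$ is tidy in $W$, and hence in $H$. It is $\Sigma_\xi$-finite by Lemma \ref{nub}(1). A characteristic finite index subgroup of $\Sigma_\xi$ fixes $V$. It therefore fixes every $t^nV$, and so it fixes $V_-$.

In the same way, there is a tidy $V'$ such that a finite index subgroup of $\Sigma_\eta$ fixes $V'_-$. By \eqref{forward}, $V_-$ and $V'_-$ are commensurable. By (B), the subgroup $\G_0\subset\G$ which commensurates $V_-$ has finite index. It contains $t$. By (C), the homomorphism
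\[\G_0\to\Q_{>0},\qquad\gamma\mapsto\frac{[\gamma V_-:\gamma V_-\cap V_-]}{[V_-:\gamma V_-\cap V_-]}\]
is trivial. As $tV_-\subset V_-$, we get $tV_-=V_-$. Likewise $tV_+=V_+$, and hence $tV=V$.

Let $V_\xi$ be the intersection of the $\Sigma_\xi$-orbit of $V$. It is fixed by the group $\langle t\rangle\Sigma_\xi$, which contains a power of every $t_{\xi\zeta}$.
\end{proof}

For a subset $z\subset H$, consider its stabiliser in $\Sigma_\xi$. Let $E_\xi(z)$ be the $\Q$-span of the image of this stabiliser in $U_\xi^{\rm ab}(K)$. A subgroup of a finitely generated nilpotent group has finite index if its image in the abelianisation does. So $z$ has a finite $\Sigma_\xi$-orbit if and only if $E_\xi(z)=U_\xi^{\rm ab}(K)$.

\begin{lemma}\label{triangle}
Let $\zeta=u\eta$ with $u\in U_\xi(K)$. If $z$ is fixed by a power of $t_{\xi\eta}$ and by a power of $t_{\xi\zeta}$, then the image $\bar u$ of $u$ in $U_\xi^{\rm ab}(K)$ lies in $E_\xi(z)$.
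\end{lemma}

\begin{proof}
Choose $n$ such that both $n$-th powers lie in $\G$ and fix $z$. Then $t_{\xi\eta}^{-n}t_{\xi\zeta}^n$ lies in $\Sigma_\xi$, fixes $z$, and has image $(\varepsilon^{-n}-1)\bar u$. Multiplication by $\varepsilon^{-n}-1$ is injective and preserves the finite dimensional space $E_\xi(z)$. It is thus bijective on $E_\xi(z)$, and $\bar u\in E_\xi(z)$.
\end{proof}

\subsection{Proof of Proposition \ref{rankone}}

Fix $\xi\neq\eta$, and put $O=V_\xi\cap W(\Sigma_\eta)$. We show that $O$ is $\Sigma_\xi$-finite.

There are finitely many cosets $hV_\eta$ with $h\in V_\xi$. A power of $t_{\eta\xi}$ permutes them, so a higher power fixes each one. Call a cusp $\zeta=u\xi$, with $1\neq u\in U_\eta(K)$, \emph{generic} if $\bar u$ avoids all those spaces $E_\eta(hV_\eta)$, $h\in V_\xi$, which are proper. The generic cusps are Zariski dense in the $\Q$-variety $R_{K/\Q}(\mathbf G/P_\xi)$.

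Let $\zeta$ be generic and $h\in V_\xi\cap V_\zeta$. Since $h\in V_\zeta$, the coset $hV_\eta$ is also fixed by a power of $t_{\eta\zeta}$. Lemma \ref{triangle}, applied at $\eta$, gives $\bar u\in E_\eta(hV_\eta)$. This space is therefore not proper, which means that $h\in W(\Sigma_\eta)$. Thus
\[V_\xi\cap V_\zeta\subset O\subset V_\xi.\]
A power of $t_{\xi\zeta}$ fixes the two outer groups, and only finitely many subgroups lie between them. So a power of $t_{\xi\zeta}$ fixes $O$. A power of $t_{\xi\eta}$ also fixes $O$, as it fixes $V_\xi$ and normalises $\Sigma_\eta$.

Write $\zeta=u'\eta$ with $u'\in U_\xi(K)$. Lemma \ref{triangle} gives $\bar u'\in E_\xi(O)$. As $\zeta$ runs over the generic cusps, the elements $\bar u'$ are Zariski dense in $R_{K/\Q}U_\xi^{\rm ab}$. Hence $E_\xi(O)$ is the whole space, and $O$ is $\Sigma_\xi$-finite.

It follows that $N(\Sigma_\xi)\subset O\subset W(\Sigma_\eta)$. By symmetry, $N(\Sigma_\eta)\subset W(\Sigma_\xi)$. By Lemma \ref{nub}(3), some $V\in\cB(H)$ is fixed by finite index subgroups of both $\Sigma_\xi$ and $\Sigma_\eta$. By (B), its $\G$-orbit is finite. The intersection of this orbit is $\G$-invariant. \qed

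\section{Proof of Theorem \ref{main} and of Theorem \ref{outer}}

By Subsection \ref{completion}, it is enough to prove Theorem \ref{main} for second countable $H$.

\subsection{Groups with a Kazhdan Factor}

We first check the hypothesis of Theorem \ref{cocycle} on $G$. This is only needed when all the factors have rank one. There are then at least two factors, and one of them is locally isomorphic to $Sp(n,1)$ with $n\geq2$, or to $F_4^{(-20)}$. By the arithmeticity theorem \cite{Ma}, all the factors have the same absolute type. So all of them have property (T).

Each simple factor is ergodic on $X=G/\G$, by Moore's theorem. For a Borel section $s:X\to G$, put $\alpha(g,x)=s(gx)^{-1}g\,s(x)\in\G$. The section can be chosen so that the word length of $\alpha(g,\cdot)$ lies in $L^2(X)$ for every $g$. This is clear for cocompact $\G$, and is proved in \cite[Section 2]{Sh} for non-uniform $\G$. Since $d(V,\gamma V)=O(|\gamma|)$, the resulting cocycle into $\Aut(H)$ is square integrable.

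Let $V_x$ be given by Theorem \ref{cocycle}. For $g\in G$, the element $g^{-1}s(g\G)$ lies in $\G$, and we put
\[\widetilde V(g)=\bigl(g^{-1}s(g\G)\bigr)V_{g\G}.\]
For each $g'\in G$ we have $\widetilde V(g'g)=\widetilde V(g)$ for almost all $g$. So $\widetilde V$ is almost everywhere constant. Since $\widetilde V(g\gamma)=\gamma^{-1}\widetilde V(g)$, this constant is a $\G$-invariant compact open subgroup.

\subsection{The Remaining Non-uniform Lattices}

Suppose that no factor has property (T) and that $\G$ is non-uniform. Then $G$ has at least two simple factors, all of rank one. By the arithmeticity theorem, a finite index subgroup of $\G$ is isomorphic to an arithmetic subgroup of an adjoint absolutely simple isotropic group $\mathbf G$ over a number field $K$. The archimedean places of $K$ correspond to the factors of $G$. Hence $K$ has infinitely many units and $\mathbf G$ has $K$-rank one.

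By Proposition \ref{rankone}, this finite index subgroup fixes some $V\in\cB(H)$. The intersection of the finite $\G$-orbit of $V$ is $\G$-invariant. \qed

\begin{remark}
Property (T) for $G$ cannot replace the assumption that $G$ is a real Lie group. The lattice $SL_3(\Z[1/p])$ in $SL_3(\R)\times SL_3(\Q_p)$ preserves no compact open subgroup of $\Q_p^3$. In Proposition \ref{zero}, the real structure enters through the divisibility of $(a^t)$.
\end{remark}

\section{Homomorphisms of Higher Rank Lattices into Abstract Commensurators}\label{homs}

We prove Theorem \ref{comm}. Every finite index subgroup of $\Lambda$ has trivial centraliser in $\Lambda$. So $\Lambda$ embeds in $\Comm(\Lambda)$ as a commensurated subgroup, and its finite index subgroups have trivial centraliser in $\Comm(\Lambda)$.

Let $\varphi:\G\to\Comm(\Lambda)$ be a homomorphism. By Theorem \ref{outer}, $\varphi(\G)$ normalises a subgroup $\Lambda'$ commensurable with $\Lambda$. As $\Lambda'$ is finitely generated, it has a characteristic finite index subgroup $\Lambda_0\subset\Lambda\cap\Lambda'$. Then $\varphi(\G)$ embeds in $\Aut(\Lambda_0)$, and $\Lambda_0$ is a free group or a surface group.

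Every homomorphism from $\G$ to $\operatorname{Out}(\Lambda_0)$ has finite image. This is due to Bridson and Wade \cite{BrW} for free groups, and to Farb and Masur \cite{FM} for surface groups. So a finite index subgroup $\G_0\subset\G$ is mapped into $\Lambda_0$. Every non-trivial subgroup of $\Lambda_0$ maps onto $\Z$, whereas $\G_0$ has finite abelianisation \cite{Ma}. Hence $\varphi(\G_0)$ is trivial. \qed

\end{document}
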